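# The Hénon–Hardy equation in a half-space: the critical Liouville theorem and a supercritical counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dai and Qin proved that $(-\Delta)^{\alpha/2}u=|x|^au^p$ has no positive Dirichlet solution in a half-space when $p$ is subcritical, and they left the critical exponent open. We show that their theorem holds at the critical exponent if and only if $a\ge0$. We then show that it cannot extend to all supercritical exponents, even for $\alpha=2$ and $a=0$. For example, $-\Delta u=u^2$ has a positive classical solution in $\mathbb R^n_+$ with zero boundary values for every $n\ge13$. Thus the unrestricted Liouville property for the Lane–Emden equation in a half-space is false.

## 1. Known and new results

Let $0<\alpha\le2$, $n\ge2$, $n>\alpha$ and $a>-\alpha$. Put $p_c(a)=\frac{n+\alpha+2a}{n-\alpha}$ and consider
$$(-\Delta)^{\alpha/2}u=|x|^au^p,\quad u\ge0\quad\text{in }\mathbb R^n_+,\qquad u=0\quad\text{in }\mathbb R^n\setminus\mathbb R^n_+. \tag{1}$$
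As in [1], solutions are continuous on $\mathbb R^n$. They belong to $C^2(\mathbb R^n_+)$ if $\alpha=2$. If $\alpha<2$, they belong to $C^{1,1}_{loc}(\mathbb R^n_+)$ and satisfy $\int u(1+|x|)^{-n-\alpha}<\infty$. Nothing else is assumed at infinity.

**Known results.** Dai and Qin [1] proved Liouville theorems below $p_c(a)$ in $\mathbb R^n$ and in $\mathbb R^n_+$. In $\mathbb R^n$ the exponent is sharp [2], and extensions to systems appeared in 2026 [3]. For the half-space problem (1), the following was known.

- *Subcritical case.* There is no positive solution for $1\le p<p_c(a)$. See [1, Theorem 1.12], and [1, §1.5] when $\alpha=2$ and $a\le-1$.
- *Critical case.* There is no positive solution if $a=0$, by Gidas–Spruck [4] and Chen–Fang–Yang [5]. For $\alpha=2$, Egnell [6] studied solutions with $u=o(|x|^{2-n})$ at infinity and proved existence when $a<0$. The case $a\ne0$ is posed as an open problem in [1, Remark 1.13].
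- *Supercritical case, with $\alpha=2$ and $a=0$.* After work of Dancer and Farina, Chen, Lin and Zou [7] excluded bounded solutions for all $p>1$. Dupaigne, Sirakov and Souplet [8] excluded solutions that are monotone in $x_n$ or bounded on finite strips. Dupaigne, Farina and Petitt [9] excluded solutions that are stable outside a compact set. These results were recently extended to systems [10, 11]. It was unknown whether the extra hypotheses can be removed, or equivalently whether every solution is monotone; see the introductions of [8, 10].

**New results.**

**Theorem 1.**

1. If $a>0$ and $1\le p\le p_c(a)$, the only solution of (1) is $u\equiv0$.
2. If $-\alpha<a<0$ and $p=p_c(a)$, then (1) has a positive solution.

The new cases are $p=p_c(a)$ in part 1 and $\alpha<2$ in part 2. Together with [4, 5], they settle the problem in [1, Remark 1.13] for $n\ge2$.

**Theorem 2.** Let $N\ge6$ and $n>N+3+\frac6{N-4}$ be integers, and let $p=\frac{N+2}{N-2}$. There is $u\in C^2(\overline{\mathbb R^n_+})$ with
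$$-\Delta u=u^p,\quad u>0\quad\text{in }\mathbb R^n_+,\qquad u=0\quad\text{on }\partial\mathbb R^n_+.$$
Writing $x=(y,z)\in\mathbb R^{n-N}\times\mathbb R^N_+$, we have $\sup_zu(y,z)\asymp(1+|y|)^{\frac{N-2}{N-4}}$. Moreover, $u\to0$ at infinity in $\{|x_n-1|\ge\frac12\}$.

This covers $p=2,\frac95,\frac53$ for all $n\ge13$, and $p=\frac{n-2}{n-6}$ for all $n\ge15$. Hence the extra hypotheses in [7–11] can be neither dropped nor replaced by polynomial growth. We make no claim about the remaining supercritical pairs $(n,p)$.

**Idea of Theorem 2.** On each slice $y=\text{const}$ we place two $N$-dimensional bubbles of width $\mu(y)$, so close together that their interaction outweighs the effect of the boundary. The width then approximately solves $-\Delta_y\mu=\kappa\mu^{N-3}$ with $\kappa>0$. This equation has positive entire solutions that decay. The centres move only by $O(\mu(0))$ in total, so they never reach the boundary. The unstable mode of the bubble gives a fast oscillator, which we solve as an initial value problem in $|y|$. This avoids resonances.

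Concentration along submanifolds at higher critical exponents, with this oscillating mode, goes back to del Pino, Musso and Pacard [12]. The equation for $\mu$ is an elliptic analogue of the bubble dynamics in [13]. Theorem 1(1) uses moving spheres centred below the boundary, as in Li–Zhang [14], with maximum principles in the style of [15, 16].

## 2. Proof of Theorem 1

### Part 1

Suppose $u\not\equiv0$. Then $u>0$ in $\mathbb R^n_+$ by the strong maximum principle. Fix $t>0$ and $z=-t\mathbf e_n$. For $\lambda\ge t$ put
$$s(x)=\frac{\lambda^2}{|x-z|^2},\qquad x^\lambda=z+s(x)(x-z),\qquad u_\lambda(x)=s(x)^{\frac{n-\alpha}2}u(x^\lambda).$$
Let $w=u_\lambda-u$ and $\Sigma_\lambda=B_\lambda(z)\cap\mathbb R^n_+$. In $\Sigma_\lambda$ we have $s>1$ and $x^\lambda=sx+(s-1)t\mathbf e_n$. Thus $x^\lambda\in\mathbb R^n_+$ and $|x^\lambda|>s|x|$. Since $a>0$ and $p\le p_c(a)$, the Kelvin transformation law gives
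$$(-\Delta)^{\alpha/2}u_\lambda=s^{\frac{n+\alpha-p(n-\alpha)}2}|x^\lambda|^au_\lambda^p>|x|^au_\lambda^p\quad\text{in }\Sigma_\lambda. \tag{2}$$
Also $w\ge0$ in the rest of $B_\lambda(z)\setminus\{z\}$, and $w=0$ on $\partial B_\lambda(z)$.

Let $D_\lambda=\Sigma_\lambda\cap\{w<0\}$. We claim two facts.

- (a) Either $D_\lambda=\emptyset$ or $|D_\lambda|\ge c>0$, with $c$ locally uniform in $\lambda$.
- (b) If $D_\lambda=\emptyset$, then $w>0$ in $\Sigma_\lambda$.

By (2), $(-\Delta)^{\alpha/2}w\ge Cw$ in $D_\lambda$, and $(-\Delta)^{\alpha/2}w>0$ at every zero of $w$ in $\Sigma_\lambda$. For $\alpha=2$, (b) is then immediate, and (a) is the maximum principle for sets of small measure [15].

For $\alpha<2$, let $H=|x-y|^{-n-\alpha}$ and $H^*=s(y)^{\frac{n+\alpha}2}|x-y^\lambda|^{-n-\alpha}$. Then $H^*\le H$ for $x,y\in B_\lambda(z)$. Inverting the integral over the exterior of the ball gives
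$$(-\Delta)^{\alpha/2}w(x)=C_{n,\alpha}\,\mathrm{P.V.}\!\int_{B_\lambda(z)}\Big[(w(x)-w(y))(H-H^*)+w(x)\big(1+s(y)^{\frac{n-\alpha}2}\big)H^*\Big]dy.$$
Suppose $x\in\Sigma_\lambda$ minimizes $w$ over the ball and $w(x)\le0$. The integrand is then nonpositive, which proves (b). It is at most $w(x)H$ outside $D_\lambda$. So a negative minimum forces $\int_{B_\lambda(z)\setminus D_\lambda}H\,dy\le C$. When $|D_\lambda|$ is small, this integral is at least $c|D_\lambda|^{-\alpha/n}$. This proves (a).

The set of $\lambda\ge t$ with $D_\lambda=\emptyset$ is closed and contains $t$. If $\lambda_0$ belongs to it, then (b) gives $|D_\lambda|\to0$ as $\lambda\to\lambda_0$. By (a) the set is open, so it equals $[t,\infty)$.

Take $\lambda=t+h$ and let $t\to\infty$. We obtain $u(x',2h-x_n)\ge u(x)$ for $0<x_n<h$, so $u$ is nondecreasing in $x_n$. In particular $u\ge c>0$ on $B_1(\rho\mathbf e_n)$, uniformly for $\rho\ge2$.

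Touch $u$ from below by a multiple of the first Dirichlet eigenfunction of $(-\Delta)^{\alpha/2}$ on this ball. At the contact point, $|x|^au^{p-1}$ is at most the first eigenvalue of the unit ball. This is impossible for large $\rho$. ∎

### Part 2

Put $\beta=\frac{n-\alpha}2$ and $q=p+1\in(2,n/\beta)$. Minimize the $\dot H^{\alpha/2}(\mathbb R^n)$ norm among functions that vanish outside $\mathbb R^n_+$ and satisfy $\int|x|^a|u|^q=1$. This problem is invariant under the dilations $u\mapsto\lambda^\beta u(\lambda\,\cdot)$.

Let $J_i=\int_{2^i<|x|<2^{i+1}}|x|^a|u|^q$. Sobolev's inequality on each annulus and Hardy's inequality give $\sum_iJ_i^{2/q}\le C\|u\|^2_{\dot H^{\alpha/2}}$. So the infimum is positive, and $\sup_iJ_i\ge c$ along a minimizing sequence. After dilations, the sequence has a nonzero weak limit $u$ by Rellich's theorem.

With $J=\int|x|^a|u|^q$, the Brezis–Lieb lemma gives $J^{2/q}+(1-J)^{2/q}\le1$, so $J=1$. Thus $u$ and $|u|$ are minimizers. A multiple of $|u|$, again called $u$, satisfies
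$$u(x)=\int_{\mathbb R^n_+}G(x,y)|y|^au^p(y)\,dy,\qquad 0<G\le C|x-y|^{\alpha-n},$$
where $G$ is the Green function of the half-space.

It remains to prove regularity. For $|x|\asymp1$ and fixed $d>0$, Hölder's inequality bounds the part of the integral over $|y-x|\ge d$. Since $p<\frac{n+\alpha}{n-\alpha}$, the usual local $L^s$ bootstrap bounds all dilates of $u$ uniformly near the unit sphere. Hence $u\le C|x|^{-\beta}$. As $\lambda\to0$, the dilates tend to zero locally in measure away from the origin. Dominated convergence in the integral then gives $u=o(|x|^{-\beta})$ at $0$, that is, $|x|^au^{p-1}=o(|x|^{-\alpha})$.

So for each $\varepsilon>0$ there is a ball $B_r(0)$ in which
$$u(x)\le C_\varepsilon+\varepsilon\int_{B_r(0)}|x-y|^{\alpha-n}|y|^{-\alpha}u(y)\,dy.$$
Iterate this inequality, using $|x|^{\alpha-n}*|x|^{-\alpha-t}=C_t|x|^{-t}$ for $0<t\le\beta$. Choosing $\varepsilon\max(C_t,C_\beta)<1$ gives $u=O(|x|^{-t})$ at $0$ for every small $t>0$.

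Thus $|x|^au^p\in L^s_{loc}(\mathbb R^n)$ for some $s>n/\alpha$. The Green representation now shows that $u$ is continuous, positive in $\mathbb R^n_+$ and zero on the boundary. Interior regularity makes it a classical solution. ∎

## 3. Setting for Theorem 2

Let $k=n-N$, $x=(y,z)\in\mathbb R^k\times\mathbb R^N$, $x_n=z_N$ and $r=|y|$. All functions of $y$ are radial, and a prime denotes $d/dr$. Set
$$\nu=\tfrac{N-2}2\ge2,\qquad \tau=\tfrac2{N-4},\qquad\gamma=\nu+\tfrac12 .$$
Then $p=1+2/\nu\le2$, and the hypothesis reads $k>3+3\tau$. For large $R$ put
$$\ell=(R^2+r^2)^{1/2},\qquad m=\ell^{-\tau},\qquad\delta=\frac m\ell=m^\nu,\qquad\theta=\frac m{\ell^2}=\frac{\delta^2}m=m^{N-3}.$$
We will choose a small $\eta>0$ first and then a large $R$. The constants $c,C$ depend only on $N$ and $k$. The symbol $o(1)$ refers to $R\to\infty$ and is uniform in $x$ and in all unknowns.

### The bubble

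Write $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$. Let $U=c_N\langle\zeta\rangle^{-2\nu}$ solve $-\Delta U=U^p$ in $\mathbb R^N$, and let $V=pU^{p-1}$. We use the classical facts that $U$ has Morse index one and is nondegenerate [17, 12]. Precisely, for $\Delta+V$ on $L^2(\mathbb R^N)$:

- The positive spectrum is one simple eigenvalue $\omega^2$. Its eigenfunction $Z_*$ is radial and decays exponentially, as do its derivatives.
- The kernel is spanned by $Z_0=-\nu U-\zeta\cdot\nabla U$ and $Z_j=-\partial_jU$ for $1\le j\le N$.

Unless stated otherwise, $j$ ranges over $\{0,\dots,N,*\}$. Put $\lambda_*=\omega^2$ and $\lambda_j=0$ for $j\ne*$. The $Z_j$ are mutually orthogonal, and
$$\int\big(|\nabla\varphi|^2-V\varphi^2\big)>0\quad\text{if }0\ne\varphi\in H^1(\mathbb R^N)\text{ and }\int\varphi Z_j=0\text{ for all }j. \tag{3}$$

### The ansatz

Let $\rho_i$ be the reflection $z_i\mapsto-z_i$. Put $D=\{z_1>0,\ z_N>0\}$ and
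$$Sv=v+v\circ\rho_1-v\circ\rho_N-v\circ\rho_1\rho_N.$$
Our solution will be $u=Sv$, where
$$\Delta v+\mathbf 1_D|Sv|^p=0\quad\text{in }\mathbb R^n. \tag{4}$$

The parameters are functions $q=(q_j)=(\mu,\xi_1,\dots,\xi_N,e)$ of $r$. Put $\zeta=(z-\xi)/\mu$ and $\sigma=\mu\langle\zeta\rangle=(\mu^2+|z-\xi|^2)^{1/2}$, and define
$$W=\mu^{-\nu}U(\zeta)=c_N\mu^\nu\sigma^{-2\nu},\qquad\mathcal V=pW^{p-1}\asymp\mu^2\sigma^{-4},\qquad Y_j=\mu^{-\nu-1}Z_j(\zeta).$$
Write $\langle f,g\rangle=\int_{\mathbb R^N}fg\,dz$. The $Y_j$ are mutually orthogonal, and $\langle Y_j,Y_j\rangle=\|Z_j\|_2^2$ does not depend on $q$. For $0\le i,l\le N$ we have $\partial_{q_i}W=Y_i$ and
$$|Y_j|+\mu|\partial_{q_i}Y_j|+\mu^2|\partial_{q_i}\partial_{q_l}Y_j|\le CW/\mu,\qquad\langle W,W\rangle=C\mu^2. \tag{5}$$

We seek $v=W+\psi+\phi$ with $\psi=eY_*$. Direct computation gives
$$\Delta v+\mathbf 1_D|Sv|^p=\Delta\phi+\mathcal V\phi+\sum_j(\Delta q_j+\lambda_j\mu^{-2}q_j)Y_j+\mathcal E, \tag{6}$$
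where $\mathcal E=T+\mathcal R$ and
$$T=\sum_{i,l=0}^Nq_i'q_l'\,\partial_{q_i}Y_l+2e'\partial_rY_*+e\Delta_yY_*,\qquad \mathcal R=\mathbf 1_D|Sv|^p-W^p-\mathcal V(\psi+\phi).$$

The centre $\xi$ will stay near $\xi^0=(\frac12,0,\dots,0,1)$. The three reflections of $\xi^0$ lie at distances $1$, $2$ and $\sqrt5$ from it. Accordingly, let
$$\Gamma=c_N(1-4^{-\nu}-5^{-\nu})>0,\qquad \mathcal E_0=(\mu')^2\partial_\mu Y_0+\Gamma\mu^\nu\mathcal V,\qquad h_j=-\frac{\langle\mathcal E_0,Y_j\rangle}{\|Z_j\|_2^{2}}.$$
The function $\mathcal E_0$ will be the main part of $\mathcal E$.

We have $\langle\partial_\mu Y_0,Y_0\rangle=0$ and $\langle\mathcal V,Y_0\rangle=\partial_\mu\int W^pdz=\nu\mu^{\nu-1}\int U^p$. Together with parity and scaling, this gives
$$h_0=-\kappa\mu^{N-3},\qquad h_1=\dots=h_N=0,\qquad h_*=c_1\frac{(\mu')^2}\mu+c_2\mu^{N-3}.$$
Here $\kappa=\nu\Gamma\|Z_0\|_2^{-2}\int U^p>0$, and $c_1,c_2$ are real constants.

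## 4. The parameters

Call a family $g=(g_j)$ of radial measurable functions *admissible* if
$$|g_j|\le\eta^2\theta\quad(0\le j\le N),\qquad|g_*|\le\eta^3\theta.$$

**Lemma 3.** Let $\eta$ be small, $R$ large and $g$ admissible. The problem
$$\Delta q_j+\lambda_j\mu^{-2}q_j=h_j+g_j,\qquad q(0)=(R^{-\tau},\xi^0,0),\quad q'(0)=0 \tag{7}$$
has a unique radial solution in $W^{2,\infty}_{loc}(\mathbb R^k)$. It satisfies
$$cm\le\mu\le Cm,\qquad|\mu'|\le C\delta,\qquad|\mu''|+|\mu'|/r\le C\theta,$$
$$|\xi'|\le C\eta^2\delta,\qquad|\xi-\xi^0|\le CR^{-\tau},\qquad |e|/m+|e'|\le C\eta^3\delta.$$

*Proof.* We solve for $\mu$, $\xi$ and $e$ in turn. Local existence, uniqueness and continuous dependence follow from the Volterra form $q_j'=r^{1-k}\int_0^rs^{k-1}\Delta q_j\,ds$. Since $k>\tau+2$, this formula also shows that
$$|\Delta q_j|\le L\theta\quad\Longrightarrow\quad|q_j''|+|q_j'|/r\le CL\theta\ \text{ and }\ |q_j'|\le CL\delta. \tag{8}$$
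The bounds on $\xi$ follow, because $\int_0^\infty\delta\,dr\le CR^{-\tau}$.

*The width.* The substitution $\mu(r)=R^{-\tau}\hat\mu(r/R)$ reduces its equation to the case $R=1$. In the variable $\log r$, the function $M=r^\tau\mu$ satisfies
$$\ddot M+(k-2-2\tau)\dot M-\Lambda M+\kappa M^{N-3}=r^{\tau+2}g_0,\qquad\Lambda=\tau(k-2-\tau)>0.$$
The right side has modulus at most $\eta^2$.

First let $g_0=0$. The energy $\frac12\dot M^2-\frac\Lambda2M^2+\frac\kappa{N-2}M^{N-2}$ tends to $0$ as $r\to0$. It decreases strictly, since $k-2-2\tau>0$. Hence $M$ stays positive, and the orbit converges to the equilibrium $M_\infty=(\Lambda/\kappa)^{1/(N-4)}$.

The linearization there has characteristic polynomial $X^2+(k-2-2\tau)X+(N-4)\Lambda$, whose roots have negative real parts. Fix a small ellipse around the equilibrium, given by a quadratic Lyapunov function. For small $\eta$ it is forward invariant for every admissible $g_0$. The unforced orbit enters its interior at a finite radius. By continuous dependence, so do all forced orbits when $\eta$ is small. Thus $\mu\asymp m$, and (8) gives the derivative bounds.

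*The oscillator.* The equation for $e$ is linear, so its solution is global. We have $|h_*|\le C\theta$ and $|h_*'|\le C\theta/\ell$. Hence $e_0=\mu^2h_*/\omega^2$ satisfies $|e_0|\le Cm\delta^2$ and $|e_0'|\le Cm\delta\theta$. The functions $P=\omega(e-e_0)/\mu$ and $Q=e'$ solve
$$P'=\frac\omega\mu Q-\frac{\mu'}\mu P+O(\delta\theta),\qquad Q'=-\frac\omega\mu P-\frac{k-1}rQ+g_*.$$
Let $\beta=(k-1)r/\ell^2\le(k-1)/r$ and $\varepsilon=(\mu\beta-\mu')/\omega$. Then $|\varepsilon|\le C\delta$ and $|\varepsilon'|+|\varepsilon|/r\le C\theta$.

Put $E=P^2+Q^2+\varepsilon PQ\asymp P^2+Q^2$. The leading part of $(\varepsilon PQ)'$ is $(\beta-\mu'/\mu)(Q^2-P^2)$. Taking $R$ so large that $\delta\le\eta^3$, we get
$$E'\le-(\beta+\mu'/\mu)E+C\theta E+C\eta^3\theta\sqrt E.$$
Now $\beta+\mu'/\mu=(\log(\ell^{k-1}\mu))'$ and $\int_0^\infty\theta\,dr\le C$. Also $(\ell^{k-1}m)^{1/2}=\ell^d/\delta$, where $d=(k-3-3\tau)/2>0$. Since $\sqrt{E(0)}\le C\delta(0)^2$, Gronwall's inequality yields
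$$\frac{\ell^d}\delta\sqrt E\le C\delta(0)R^d+C\eta^3\int_0^r\ell(s)^{d-1}ds\le C\eta^3\ell^d.$$
This gives the bounds on $e$. ∎

## 5. The linear problem

Let $q$ be as in Lemma 3. For $t\ge0$ define
$$B=m\delta\,\sigma^{-\gamma},\qquad w=(\sigma^{-2}+\ell^{-2})B,\qquad\|\phi\|=\sup\frac{|\phi|}B,\qquad\|f\|_{(t)}=\operatorname*{ess\,sup}\frac{|f|}{w+t\mu^{-2}B}.$$
Note that $B\asymp m^{1/2}\langle\zeta\rangle^{-\gamma}$, so $B\to0$ at infinity. Since $\gamma>2$,
$$\langle B,W\rangle\le Cm^{5/2}\delta. \tag{9}$$

Fix $\chi_j\in C_c^\infty(\mathbb R^N)$ such that $\int\chi_iZ_j$ equals $1$ for $i=j$ and $0$ otherwise. Put $A=\omega^2+1$ and
$$\Pi\phi=\sum_j\langle\phi,Y_j\rangle\,\mu^{-\nu-1}\chi_j(\zeta).$$
Then $\langle\Pi\phi,Y_j\rangle=\langle\phi,Y_j\rangle$. We add this term to the linearized operator to make it invertible. It will vanish for the final solution. Below, solutions lie in $W^{2,s}_{loc}(\mathbb R^n)$ for all $s<\infty$.

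**Lemma 4.** For large $R$ and $\|f\|_{(0)}<\infty$, the equation
$$-\Delta\phi-\mathcal V\phi+A\mu^{-2}\Pi\phi=f\quad\text{in }\mathbb R^n \tag{10}$$
has a unique solution with $\|\phi\|<\infty$. It satisfies $|\phi|+m|\nabla\phi|\le C\|f\|_{(0)}B$.

*Proof.* **Step 1: a barrier.** We have $B=\ell^{-b}\sigma^{-\gamma}$ with $b=1+2\tau<k-2$ and $\gamma<N-2$. Moreover,
$$-\Delta_y\ell^{-b}\ge b(k-2-b)\ell^{-b-2},\qquad-\Delta_z\sigma^{-\gamma}\ge\gamma(N-2-\gamma)\sigma^{-\gamma-2}.$$
Lemma 3 gives $|\nabla_y\sigma|\le C\delta$ and $|\Delta_y\sigma|\le C(\delta/\ell+\delta^2/\sigma)$. So the remaining terms of $\Delta B$ are $O(\delta w)$, and $-\Delta B\ge cw$.

By exhaustion with balls and the maximum principle, $(-\Delta+t\mu^{-2})\phi=f$ has a unique solution with $\|\phi\|<\infty$ whenever $\|f\|_{(t)}<\infty$. It satisfies
$$\|\phi\|\le C\|f\|_{(t)}\quad\text{uniformly in }t\ge0. \tag{11}$$

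Put $K\phi=\mathcal V\phi-A\mu^{-2}\Pi\phi$ and $\mathcal L_t=-\Delta+t\mu^{-2}-K$. Split at $|\zeta|=\rho\ge1$, and use $\mathcal V\le C\langle\zeta\rangle^{-2}\sigma^{-2}$ and $\gamma\ge\frac52$. This gives
$$|K\phi|\le C\Big(\sup_{|\zeta|\le\rho}\frac{|\phi|}B+\rho^{-1/2}\|\phi\|\Big)\sigma^{-2}B. \tag{12}$$
In particular $\|K\phi\|_{(t)}\le C\|\phi\|/t$. So $\mathcal L_{t_1}$ is invertible for some large constant $t_1$.

**Step 2: an a priori estimate.** We claim that for large $R$,
$$\|\phi\|\le C_0\|\mathcal L_t\phi\|_{(t)}\quad\text{whenever }0\le t\le t_1\text{ and }\|\phi\|<\infty. \tag{13}$$

Otherwise there are $R_i\to\infty$, admissible $g^i$, numbers $t^i\to t$ and functions $\phi_i$ with $\|\phi_i\|=1$ and $\|\mathcal L_{t^i}\phi_i\|_{(t^i)}\to0$. By (11) and (12), $|\phi_i|\ge cB$ at some points $(y_i,z_i)$ where $|\zeta|$ stays bounded. Let $\mu^i,\xi^i$ be the values of the parameters at $y_i$, and put
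$$\Phi_i(s,\zeta)=\frac{\phi_i(y_i+\mu^is,\ \xi^i+\mu^i\zeta)}{B(y_i,\xi^i)},\qquad (s,\zeta)\in\mathbb R^k\times\mathbb R^N.$$
Since $|\mu'|+|\xi'|+\mu/\ell=o(1)$, the rescaled coefficients converge locally uniformly. By elliptic estimates, a subsequence of $\Phi_i$ converges in $C^1_{loc}$ to some $\Phi\not\equiv0$ with $|\Phi|\le\langle\zeta\rangle^{-\gamma}$. Dominated convergence in the nonlocal term gives
$$\Delta_s\Phi+\Delta_\zeta\Phi+(V-t)\Phi=A\sum_jb_j(s)\chi_j(\zeta),\qquad b_j=\int\Phi Z_j\,d\zeta.$$
Testing with $Z_j$ gives $\Delta_sb_j=(A+t-\lambda_j)b_j$. The function $b_j$ is bounded and $A+t-\lambda_j\ge1$, so $b_j=0$.

Kato's inequality now gives $\Delta|\Phi|\ge-C\langle\zeta\rangle^{-\gamma-4}$. Since $\gamma+1<N-2$, the function $|\Phi|-C'\langle\zeta\rangle^{-\gamma-1}$ is subharmonic in $\mathbb R^n$ for large $C'$. Its averages over large balls tend to zero, so it is nonpositive. By interior estimates, $\Phi$ and its derivatives of order at most three are $O(\langle\zeta\rangle^{-\gamma-1})$, uniformly in $s$.

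As $2(\gamma+1)>N$, the function $H(s)=\int\Phi^2d\zeta$ is bounded and $C^2$. Translating in $s$ and passing to another limit, we may assume that $H$ attains its positive supremum. At that point,
$$0\ge\tfrac12\Delta_sH=\int\big(|\nabla_s\Phi|^2+|\nabla_\zeta\Phi|^2-V\Phi^2+t\Phi^2\big)d\zeta>0$$
by (3). This contradiction proves (13).

**Step 3: existence.** Suppose $\mathcal L_t$ is invertible for some $t\in(0,t_1]$. For $0<t'<t$, write $\mathcal L_{t'}\phi=f$ as
$$\phi=\mathcal L_t^{-1}\big(f+(t-t')\mu^{-2}\phi\big).$$
By (13), this is a contraction if $C_0(1-t'/t)\le\frac12$. Starting from $t_1$, we therefore reach every $t>0$. Since $\|f\|_{(t)}\le\|f\|_{(0)}$, we can let $t\to0$ along a subsequence and obtain a solution of (10).

Uniqueness and the bound on $\phi$ follow from (13). The gradient bound is the interior estimate on balls of radius $\mu(y)$, on which $\mu$ and $B$ vary by bounded factors. ∎

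For this solution put
$$b_j=\langle\phi,Y_j\rangle,\qquad\mathcal C_j=2\langle\nabla_y\phi,\nabla_yY_j\rangle+\langle\phi,\Delta_yY_j\rangle.$$
Test (10) with $\varphi(y)Y_j$, where $\varphi\in C_c^\infty(\mathbb R^k)$. The integrations by parts are justified by (5) and (9). Since $(\Delta_z+\mathcal V)Y_j=\lambda_j\mu^{-2}Y_j$, we obtain
$$-\Delta_yb_j+(A-\lambda_j)\mu^{-2}b_j=\langle f,Y_j\rangle-\mathcal C_j \tag{14}$$
in the sense of distributions. By (9), $b_j\to0$ as $r\to\infty$.

## 6. The error terms

**Lemma 5.** Let $q$ be as in Lemma 3, and let $\phi$ solve (10) with $|f|\le w$. Then
$$|\mathcal E|+\theta|Y_j|\le o(1)\,w,\qquad|\mathcal C_j|\le o(1)\,\theta, \tag{15}$$
and
$$|\langle\mathcal E-\mathcal E_0,Y_j\rangle|\le\begin{cases}(C\eta^3+o(1))\,\theta,&0\le j\le N,\\(C\eta^4+o(1))\,\theta,&j=*.\end{cases} \tag{16}$$

*Proof.* **The terms $\mathcal C_j$ and $T$.** By (5) and Lemma 3,
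$$|\nabla_yY_j|\le C\delta m^{-2}W,\qquad|\Delta_yY_j|\le C\delta^2m^{-3}W.$$
So (9) gives $|\mathcal C_j|\le C\delta m^{-3}\langle B,W\rangle\le Cm^{1/2}\theta$.

We also have $|T|+\theta|Y_j|\le C\ell^{-2}W$. Using $w\ge\sigma^{-3/2}\ell^{-1/2}B$, $\sigma\ge cm$ and $\nu\ge2$, we find
$$\frac{\ell^{-2}W}{w}\le C\ell^{-3/2}m^{-1}\sigma^{2-\nu}\le C\ell^{-3/2}m^{1-\nu}=C\ell^{-1/2}=o(1).$$

Next consider the inner products of $T-(\mu')^2\partial_\mu Y_0$ with the $Y_j$. There are four kinds of terms.

- The mixed terms $2\mu'\xi_i'\partial_\mu Y_i$ contribute nothing. Indeed, $\partial_\mu Y_i$ is orthogonal to $Y_j$ for $j\neq i$ by parity, and to $Y_i$ because $Y_i$ has constant norm.
- The terms quadratic in $\xi'$ contribute $O(\eta^4\theta)$.
- The term $2e'\partial_rY_*$ contributes $O(\eta^3\theta)$. It contributes nothing for $j=*$, because $Y_*$ has constant norm.
- The term $e\Delta_yY_*$ contributes $O(\delta\theta)$.

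**The term $\mathcal R$ where $\sigma\ge\frac14$.** Everywhere we have $|\psi|\le C\eta^3\delta W$ and $|\phi|\le Cm\delta\sigma^{-\gamma}$. So in this region $W+|\psi|+|\phi|\le C\delta\sigma^{-\gamma}$. Since $\xi\in D$, the reflections of a point $z\in D$ are farther from $\xi$ than $z$ is. Hence
$$|Sv|\le C\delta\sigma^{-\gamma}\quad\text{in }D\cap\{\sigma\ge\tfrac14\}. \tag{17}$$
We have $\delta^p=\delta m^2$ and $\gamma p\ge\gamma+2$. It follows that
$$|\mathcal R|\le C\delta m^2\sigma^{-\gamma-2}\le C\min(mw,\ \delta\mathcal V)\quad\text{where }\sigma\ge\tfrac14. \tag{18}$$

**The term $\mathcal R$ where $\sigma<\frac14$.** This region lies in $D$. Write $Sv=v+I$. At the three reflected points, $\psi+\phi=o(1)\delta$. Expanding $W$ at these points gives
$$I=\mu^\nu\big(\Gamma+O(\sigma)+o(1)\big). \tag{19}$$
Since $1<p\le2$, for all real $t$ we have
$$\big||W+t|^p-W^p-\mathcal Vt\big|\le C\mathcal V\,t^2/W.$$
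We apply this with $t=\psi+\phi+I$. Using $W\asymp\delta\sigma^{-2\nu}$ and $W\le C/\delta$, we get
$$\frac{\psi^2}W\le C\eta^6\delta,\qquad\frac{\phi^2}W\le C\frac{m^2\delta}\sigma\le Cm\delta,\qquad\frac{I^2}W\le C\delta\sigma^{2\nu}.$$
In particular $|\mathcal R|\le C\delta\mathcal V\le Cmw$ in this region. This completes the proof of (15).

Combining these bounds with (18) and (19), we obtain on all of $\mathbb R^n$
$$|\mathcal R-\Gamma\mu^\nu\mathcal V|\le C\big(\sigma+\eta^6+o(1)\big)\delta\mathcal V.$$
By scaling, $\langle\delta\mathcal V,|Y_j|\rangle\le C\theta$ and $\langle\sigma\delta\mathcal V,|Y_j|\rangle\le Cm\theta$. Together with the list above, this proves (16). ∎

## 7. Proof of Theorem 2

**The map.** Let $\mathcal K$ be the set of pairs $(g,F)$ such that $g$ is admissible and $F\in L^\infty(\mathbb R^n)$ is radial in $y$ with $|F|\le1$. In the weak-$*$ topology of $L^\infty$, the set $\mathcal K$ is convex, compact and metrizable.

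Given $(g,F)\in\mathcal K$, let $q$ solve (7), and then let $\phi$ solve (10) with $f=wF$. By uniqueness, $\phi$ is radial in $y$. Define
$$\tilde g_j=\frac{\mathcal C_j-\langle\mathcal E-\mathcal E_0,Y_j\rangle}{\|Z_j\|_2^{2}},\qquad\tilde F=\frac1w\Big(\sum_j(h_j+g_j)Y_j+\mathcal E\Big).$$
Since $|h_j+g_j|\le C\theta$, Lemma 5 gives
$$|\tilde g_j|\le(C\eta^3+o(1))\theta\quad(0\le j\le N),\qquad|\tilde g_*|\le(C\eta^4+o(1))\theta,\qquad|\tilde F|\le o(1).$$
Fix $\eta$ small and then $R$ large. Then $(g,F)\mapsto(\tilde g,\tilde F)$ maps $\mathcal K$ into itself.

**Continuity.** Let $(g^i,F^i)\to(g,F)$ weak-$*$. The corresponding $q^i$ are bounded in $W^{2,\infty}_{loc}$. By compactness and uniqueness in Lemma 3, $q^i\to q$ in $C^1_{loc}$ and $\Delta q^i\to\Delta q$ locally weak-$*$. Hence $w^iF^i\to wF$ locally weak-$*$.

The $\phi^i$ are bounded in every $W^{2,s}_{loc}$. By uniqueness in Lemma 4, $\phi^i\to\phi$ in $C^1_{loc}$. Here and below, the integrals in $z$ pass to the limit because the bounds of Sections 5 and 6 dominate the integrands, locally uniformly in $y$.

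The only second derivatives in $(\tilde g,\tilde F)$ are $\Delta\mu$ and $\Delta\xi$, which enter through $\Delta_yY_j$. These and $g$ enter affinely, with coefficients that converge locally uniformly. All other terms converge pointwise and are locally bounded. So the map is weak-$*$ continuous. By the Schauder–Tychonoff theorem, it has a fixed point.

**The fixed point solves (4).** At the fixed point, $f=\sum_j(h_j+g_j)Y_j+\mathcal E$. The definitions of $h_j$ and $\tilde g_j$ then give
$$\langle f,Y_j\rangle=\|Z_j\|_2^2(h_j+g_j)+\langle\mathcal E,Y_j\rangle=\mathcal C_j.$$
So the right side of (14) vanishes. Since $A>\lambda_j$ and $b_j\to0$ at infinity, the maximum principle gives $b_j=0$. Thus $\Pi\phi=0$ and $\Delta\phi+\mathcal V\phi=-f$. By (6) and (7), $v$ solves (4).

**Regularity.** The function $u=Sv$ is $C^1$, even in $z_1$ and odd in $z_N$. Applying $S$ to (4) gives
$$-\Delta u=\operatorname{sgn}(z_N)\,|u|^p\quad\text{in }\mathbb R^n.$$
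The right side is locally Lipschitz, because $u=0$ on $\{z_N=0\}$. Hence $u\in C^2(\mathbb R^n)$.

**Positivity.** Where $\sigma<\frac14$ we have $|\psi|+|\phi|=o(1)W$. So (19) gives
$$u=(1+o(1))W+O(\delta)\quad\text{where }\sigma<\tfrac14. \tag{20}$$
Together with (17), this shows that $u\ge-C\delta(1+\sigma)^{-\gamma}$ in $D$. By evenness in $z_1$, $\liminf_{|x|\to\infty}u\ge0$ in $\mathbb R^n_+$.

The function $u$ is superharmonic in $\mathbb R^n_+$ and vanishes on the boundary. Therefore $u\ge0$. By (20), $u\not\equiv0$, so $u>0$ in $\mathbb R^n_+$.

**Asymptotics.** By (17) and (20), $\sup_zu(y,z)\asymp\mu^{-\nu}\asymp\ell^{\frac{N-2}{N-4}}$. If $|x_n-1|\ge\frac12$, then $\sigma\ge\frac14$, and (17) gives the stated decay. ∎

## References

1. W. Dai, G. Qin, *Liouville type theorems for fractional and higher order Hénon–Hardy type equations via the method of scaling spheres*, arXiv:1810.02752.
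2. B. Barrios, A. Quaas, *The sharp exponent in the study of the nonlocal Hénon equation in $\mathbb R^n$*, arXiv:1901.08031.
3. OpenAI, *The subcritical Hénon–Lane–Emden conjecture*, preprint (2026); L. Mei, J. Wei, arXiv:2610.10188; K. Li, H. Lu, Z. Zhang, arXiv:2610.22802; P. Le, arXiv:2611.02448.
4. B. Gidas, J. Spruck, *A priori bounds for positive solutions of nonlinear elliptic equations*, Comm. PDE 6 (1981).
5. W. Chen, Y. Fang, R. Yang, *Liouville theorems involving the fractional Laplacian on a half space*, Adv. Math. 274 (2015).
6. H. Egnell, *Positive solutions of semilinear equations in cones*, Trans. AMS 330 (1992).
7. Z. Chen, C.-S. Lin, W. Zou, *Monotonicity and nonexistence results to cooperative systems in the half space*, J. Funct. Anal. 266 (2014).
8. L. Dupaigne, B. Sirakov, P. Souplet, *A Liouville-type theorem for the Lane–Emden equation in a half-space*, arXiv:2003.11466.
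9. L. Dupaigne, A. Farina, T. Petitt, *Liouville-type theorems for the Lane–Emden equation in the half-space and cones*, J. Funct. Anal. 284 (2023).
10. Y. Li, P. Souplet, *Liouville theorem for monotone solutions of the Lane–Emden system in a half-space*, arXiv:2611.02113.
11. Z. Cheng, L.-H. Huang, W. Zou, *Nonexistence of positive solutions stable outside a compact set for the Lane–Emden system in a half-space*, arXiv:2611.10421.
12. M. del Pino, M. Musso, F. Pacard, *Bubbling along boundary geodesics near the second critical exponent*, J. Eur. Math. Soc. 12 (2010).
13. C. Cortázar, M. del Pino, M. Musso, *Green's function and infinite-time bubbling in the critical nonlinear heat equation*, J. Eur. Math. Soc. 22 (2020).
14. Y. Y. Li, L. Zhang, *Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations*, J. Anal. Math. 90 (2003).
15. H. Berestycki, L. Nirenberg, *On the method of moving planes and the sliding method*, Bol. Soc. Brasil. Mat. 22 (1991).
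16. W. Chen, Y. Li, R. Zhang, *A direct method of moving spheres on fractional order equations*, J. Funct. Anal. 272 (2017).
17. G. Bianchi, H. Egnell, *A note on the Sobolev inequality*, J. Funct. Anal. 100 (1991).
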